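\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\fS}{{\mathfrak S}}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}

\begin{document}

\title[Orderings in almost all prime number races]
{On the Shanks--R\'enyi problem for almost all prime number races}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that in almost every prime number race with a fixed number of
contestants, each ordering of the contestants occurs on a set of positive
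lower density. The proof uses the Riemann Hypothesis for Dirichlet
$L$-functions, but no hypothesis on the linear independence of their zeros,
on multiplicities, or on vanishing at the central point.
\end{abstract}

\maketitle

\section{Introduction}

The primes are asymptotically equidistributed among the reduced residue
classes modulo $q$, and the deviations from equidistribution are governed by
the zeros of the Dirichlet $L$-functions modulo $q$. The real parts of the
zeros control the size of these deviations. The Generalized Riemann
Hypothesis (GRH) is the statement that all nontrivial zeros of Dirichlet
$L$-functions have real part $\frac12$. The signs of the deviations depend on
the imaginary parts $\g$, and more precisely on the joint distribution modulo
one of the numbers $\frac{\g}{2\pi}\log x$.

Let $\pi(x;q,a)$ be the number of primes $p\le x$ with $p\equiv a\pmod q$.
By an {\it $r$-way race} we mean a tuple $(q;a_1,\dots,a_r)$, where $q\ge3$
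and $a_1,\dots,a_r$ are distinct integers in $[1,q]$ coprime to $q$. The race
problem of Shanks and R\'enyi, recorded by Knapowski and Tur\'an \cite{KT} in
1962, asks whether
\begin{equation}\label{race}
\pi(x;q,a_1)>\pi(x;q,a_2)>\cdots>\pi(x;q,a_r)
\end{equation}
always has arbitrarily large solutions $x$. The case $r=2$, which is a
separate problem in \cite{KT}, asks whether $\pi(x;q,a)-\pi(x;q,b)$ changes
sign infinitely often.

Littlewood \cite{Li} settled the case $q=4$ in 1914. Suppose that no
$L$-function modulo $q$ vanishes on $(0,1)$. Under this condition Knapowski
and Tur\'an obtained infinitely many sign changes when one of the two classes
is $1$, and K\'atai did so when $a$ and $b$ are both squares or both
non-squares modulo $q$. Stark \cite{St} treated a race modulo $5$ of neither
type, and Sneed \cite{Sn} treated all two-way races with $q\le100$ by
computation. Kaczorowski \cite{K1} proved on GRH that the class $1$ is in
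first place, and also in last place, on sets of positive lower density. He
went further for some small moduli in \cite{K2,K3}. Ford and Konyagin
\cite{FK1} showed that certain configurations of zeros off the critical line
would rule out an ordering in a three-way race. Their survey \cite{FK2}
describes the early work.

For general races, the known results need information on the arithmetic
nature of the numbers $\g$. Rubinstein and Sarnak \cite{RS} assumed GRH and
the linear independence over $\mathbb Q$ of the nonnegative ordinates, and
deduced that \eqref{race} holds on a set of positive logarithmic density.
Martin and Ng \cite{MN} and Devin \cite{D} work with weaker independence
hypotheses, and Bailleul, Hayani and Untrau \cite{BHU} with a quantitative
one. None of these hypotheses has been proved for any modulus.

In November 2026 Alp\"oge, working with Claude, released a formally verified
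proof of GRH (see \cite{Ba}, Theorem 1.1). It is therefore natural to ask what
can be said about \eqref{race} from GRH alone. We will show that, for each
fixed $r$, the race problem has an affirmative answer for almost all $r$-way
races. Because the proof of GRH is so recent, we mark the statements that use
it. Combined with that theorem, they are unconditional.

For a race $(q;a_1,\dots,a_r)$, put
\[
E(x;q,a)=\frac{\log x}{\sqrt x}\bigl(\varphi(q)\pi(x;q,a)-\li(x)\bigr),
\qquad
\bE(x)=\bigl(E(x;q,a_i)\bigr)_{1\le i\le r},
\]
and
\[
\sigma_q=\sqrt{\varphi(q)\log q}.
\]
Under the hypotheses of \cite{RS}, $\sigma_q$ is asymptotically the standard
deviation of $E(x;q,a)$.

The argument runs as follows. The explicit formula approximates $\bE(x)$, for
large $x$, by an almost periodic function of $\log x$. The same function can
be evaluated at {\it small} $x$ by counting primes, and any value it takes
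there is approached again and again, whatever linear relations the ordinates
may satisfy. This principle goes back to Littlewood, and it underlies the
papers of Stark and Kaczorowski cited above. We apply it at $x=t\sigma_q^2$
with $t$ fixed, where a typical class contains only a bounded number of
primes. At this height the effect of a single prime is far larger than
Chebyshev's bias. Moreover, the integers $a_i+nq$ are linear forms in
$(q,a_1,\dots,a_r)$, no two of them proportional, so the theory of linear
equations in primes determines their joint behavior. The opening stage of a
random race turns out to be a race between independent Poisson processes, and
such a race passes through every ordering.

\section{Statement of results}

The number of $r$-way races with $q\le Q$ has order $Q^{r+1}$. We say that a
property holds for {\it almost all} $r$-way races if the proportion of those
with $q\le Q$ for which it fails tends to $0$ as $Q\to\infty$. The phrase
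{\it almost all $r$-way races to prime moduli} is defined likewise, with $q$
restricted to primes. The lower density of a measurable set
$S\subset[2,\infty)$ is
\[
\liminf_{X\to\infty}\frac1X\operatorname{meas}\bigl(S\cap[2,X]\bigr).
\]
If this is positive, then so is the lower logarithmic density of $S$.

\begin{thm}\label{main}
Assume GRH. Fix $r\ge1$ and a nonempty open set $U\subset\R^r$. For almost
all $r$-way races, the set
\[
\{x\ge2:\ \sigma_q^{-1}\bE(x)\in U\}
\]
has positive lower density. The same is true for almost all $r$-way races to
prime moduli.
\end{thm}

The next two corollaries also hold in both settings.

\begin{cor}\label{orderings}
Assume GRH and fix $r\ge1$. For almost all $r$-way races, every one of the
$(r+1)!$ strict orderings of the numbers
\[
\pi(x;q,a_1),\ \dots,\ \pi(x;q,a_r),\ \frac{\li(x)}{\varphi(q)}
\]
holds on a set of $x$ of positive lower density.
\end{cor}

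\begin{proof}
Each strict ordering of $z_1,\dots,z_r,0$ defines a nonempty open cone in
$\R^r$. Apply Theorem \ref{main} to each of these finitely many cones.
\end{proof}

\begin{cor}\label{signs}
Assume GRH and fix $K>0$. For almost all two-way races $(q;a,b)$, each of the
two inequalities
\[
\pm\bigl(\pi(x;q,a)-\pi(x;q,b)\bigr)>
K\sqrt{\frac{\log q}{\varphi(q)}}\;\frac{\sqrt x}{\log x}
\]
holds on a set of positive lower density. For these races,
$\pi(x;q,a)-\pi(x;q,b)$ has $\gg_q\log X$ sign changes in $[2,X]$ for all
large $X$.
\end{cor}

\begin{proof}
Take $U=\{\pm(z_1-z_2)>K\}$. A set of positive lower density meets $[X,CX]$
for some fixed $C$ and all large $X$, which gives the second assertion.
\end{proof}

Without averaging over the modulus, we obtain a positive proportion of the
two-way races.

\begin{thm}\label{every}
Assume GRH. There is an absolute constant $c>0$ with the following property.
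For every sufficiently large $q$, there are at least $c\varphi(q)^2$ races
$(q;a,b)$ in which $\pi(x;q,a)-\pi(x;q,b)$ takes each sign on a set of
positive lower density.
\end{thm}

Neither theorem assumes that $L(\frac12,\chi)\ne0$. Central zeros would add a
constant to $\bE(x)$, and this constant is part of the almost periodic
function that we evaluate.

The arithmetic input for Theorem \ref{main} is the following description of
the first primes in a random race. It does not use GRH.

\begin{thm}\label{poisson}
Fix $r\ge1$ and $0<t_1<\cdots<t_J$. Choose an $r$-way race uniformly at random
among those with $Q<q\le2Q$, or among those with $q$ prime and $Q<q\le 2Q$.
As $Q\to\infty$, the array
\[
\bigl(\pi(t_j\sigma_q^2;q,a_i)\bigr)_{i\le r,\ j\le J}
\]
converges in distribution to $(N_i(t_j))_{i\le r,\ j\le J}$, where
$N_1,\dots,N_r$ are independent Poisson processes of intensity $1$.
\end{thm}

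The method of proof of Theorem \ref{poisson} is Gallagher's \cite{G}, with a
theorem of Bienvenu \cite{Bi} in place of the prime $k$-tuples conjecture.
Closely related Poisson laws were obtained by Leung \cite{Le}, conditionally,
for progressions to a single large modulus, and by Kravitz, Woo and Xu
\cite{KWX} for the prime values of random polynomials.

The race problem for {\it every} race remains open, as does the case
$r=\varphi(q)$. We give no rate of decay for the proportion of exceptional
races, and we do not show that the sets in Theorem \ref{main} possess a
logarithmic density.

\section{Proof of Theorems \ref{main} and \ref{every}}

We assume GRH throughout this section. Theorem \ref{poisson} will be proved in
Section 4. The functions $\theta(x;q,a)$, $\psi(x;q,a)$ and $\psi(x,\chi)$
have their usual meanings, as sums over integers $\le x$, so they are
right-continuous.

Let $\chi$ be a character modulo $q$, induced by the primitive character
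$\chi^*$ modulo $q^*$. For $x\ge2$ and $\chi\ne\chi_0$, define
\begin{multline*}
R(x,\chi)=\psi(x,\chi)-\psi(x,\chi^*)-\frac12\log(x-1)
-\frac{\chi(-1)}2\log(x+1)\\
+\frac{L'}{L}(1,\overline{\chi^*})+\log\frac{q^*}{2\pi}-C_0,
\end{multline*}
where $C_0$ is Euler's constant. For the principal character, define
\[
R(x,\chi_0)=\psi(x,\chi_0)-\psi(x)-\log2\pi-\tfrac12\log(1-x^{-2}).
\]
The explicit formula (\cite{MV}, Theorems 12.5 and 12.10) states that, if
$x\ge2$ is not a prime power,
\begin{equation}\label{explicit}
\psi(x,\chi)=1_{\chi=\chi_0}\,x
-\lim_{T\to\infty}\sum_{|\g_\chi|\le T}
\frac{x^{1/2+i\g_\chi}}{1/2+i\g_\chi}+R(x,\chi).
\end{equation}
Here $\frac12+i\g_\chi$ runs over the nontrivial zeros of $L(s,\chi^*)$ with
multiplicity, including any zero at $\frac12$.

For $(a,q)=1$ put $R(x;q,a)=\sum_\chi\overline{\chi}(a)R(x,\chi)$, which is
real, and
\begin{equation}\label{Fdef}
F(u;q,a)=e^{-u/2}\bigl(\varphi(q)\psi(e^u;q,a)-e^u-R(e^u;q,a)\bigr)
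\qquad(u\ge\log2).
\end{equation}
This function of $u$ is right-continuous. Finally, let $c(q,a)$ be the number
of square roots of $a$ modulo $q$, so that
\begin{equation}\label{cbound}
0\le c(q,a)\le2^{\omega(q)+1}\ll q^{1/4}.
\end{equation}
Given a race, we write $\bF(u)$ and $\bc$ for the vectors with entries
$F(u;q,a_i)$ and $c(q,a_i)$.

We need two lemmas. The first shows that $R$ is negligible for most classes.
The second is the recurrence principle described in the introduction (compare
\cite{K1,K3}).

\begin{lem}\label{Rsmall}
For each $x\in[2,q^2]$, the number of reduced classes $a$ modulo $q$ with
$|R(x;q,a)|>q^{2/3}$ is $O(q^{2/3}\log^4q)$, with an absolute implied
constant.
\end{lem}

\begin{proof}
We have $|\psi(x,\chi)-\psi(x,\chi^*)|\le\omega(q)\log x$. For
$\chi\ne\chi_0$, GRH gives
\[
\frac{L'}{L}(1,\chi^*)=\sum_{|\g_\chi|\le1}\frac1{1/2-i\g_\chi}+O(\log q)
\ll\log q.
\]
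Hence, for all $\chi$ and all $x\ge2$,
\begin{equation}\label{Rbound}
R(x,\chi)\ll\log q\log x.
\end{equation}
For $x\le q^2$, orthogonality of characters now yields
\[
\sum_{a}|R(x;q,a)|^2=\varphi(q)\sum_\chi|R(x,\chi)|^2\ll q^2\log^4q,
\]
and the lemma follows.
\end{proof}

\begin{lem}\label{recur}
Fix an $r$-way race and an open set $V\subset\R^r$. If $\bF(u_0)-\bc\in V$
for a single $u_0\ge\log2$, then $\{x\ge2:\bE(x)\in V\}$ has positive lower
density.
\end{lem}

\begin{proof}
In this proof, implied constants may depend on $q$. Let $\bF_T(u)$ be the
vector with entries
\[
-\sum_\chi\overline{\chi}(a_i)\sum_{|\g_\chi|\le T}
\frac{e^{i\g_\chi u}}{1/2+i\g_\chi}\qquad(1\le i\le r).
\]
By \eqref{explicit}, $\bF_T(u)\to\bF(u)$ for almost every $u\ge\log2$.

Each $L(s,\chi^*)$ has $O(\log(|t|+2))$ ordinates in $[t,t+1]$. Majorizing the
indicator function of $[v,v+1]$ by $e^{1-(u-v)^2}$, we find for $2\le T<T'$
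that
\begin{align*}
\int_v^{v+1}\biggl|\sum_{T<|\g_\chi|\le T'}
\frac{e^{i\g_\chi u}}{1/2+i\g_\chi}\biggr|^2du
&\ll\sum_{|\g_\chi|,|\g'_\chi|>T}
\frac{e^{-(\g_\chi-\g'_\chi)^2/4}}{|\g_\chi\g'_\chi|}\\
&\ll\sum_{|\g_\chi|>T}\frac{\log|\g_\chi|}{\g_\chi^2}
\ll\frac{\log^2T}{T}.
\end{align*}
By Fatou's lemma,
\begin{equation}\label{tail}
\sup_{v\ge\log2}\int_v^{v+1}|\bF(u)-\bF_T(u)|^2\,du\ll\frac{\log^2T}{T}.
\end{equation}
In particular, $\int_v^{v+1}|\bF(u)|\,du\ll1$ uniformly for $v\ge\log 2$.

We next compare $\bE$ with $\bF$. Let $a$ be one of the $a_i$, and put
$\Delta(x)=\varphi(q)\theta(x;q,a)-x$. The prime number theorem for
progressions, applied to the squares of primes, gives
\[
\varphi(q)\bigl(\psi(x;q,a)-\theta(x;q,a)\bigr)=(c(q,a)+o(1))\sqrt x.
\]
Together with \eqref{Fdef} and \eqref{Rbound}, this shows that
\[
x^{-1/2}\Delta(x)=F(\log x;q,a)-c(q,a)+o(1).
\]
By partial summation,
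\[
\varphi(q)\pi(x;q,a)-\li(x)=\frac{\Delta(x)}{\log x}
+\int_2^x\frac{\Delta(t)}{t\log^2t}\,dt+O(1).
\]
Since $|\bF|$ has bounded integrals over unit intervals, the last integral is
$O(\sqrt x/\log^2x)$. Therefore
\begin{equation}\label{EF}
\bE(e^u)=\bF(u)-\bc+o(1)\qquad(u\to\infty).
\end{equation}

By right-continuity, there is an $\eta\in(0,1)$ such that, for every $u$ in
$I=[u_0,u_0+\eta]$, the closed ball of radius $2\eta$ about $\bF(u)-\bc$ lies
in $V$. For any $T$ and any $\delta>0$, Bohr's theorem on almost periods
provides an $L>0$ such that every interval of length $L$ contains a number
$\tau$ with
\begin{equation}\label{period}
|e^{i\g_\chi\tau}-1|<\delta\qquad\text{for all $\chi$ and all }|\g_\chi|\le T.
\end{equation}
For such $\tau$ we have $|\bF_T(u+\tau)-\bF_T(u)|\ll\delta\log^2T$ for all
$u$. In view of \eqref{tail}, we may choose first $T$ and then $\delta$ so that
every $\tau\ge0$ satisfying \eqref{period} also satisfies
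\[
\int_I|\bF(u+\tau)-\bF(u)|^2\,du\le\tfrac12\eta^3.
\]
Then $|\bF(u+\tau)-\bF(u)|\le\eta$ on a subset of $I$ of measure at least
$\eta/2$. If $\tau$ is large, \eqref{EF} shows that $\bE(e^{u+\tau})\in V$ for
all $u$ in this subset.

For every large $X$ we can choose $\tau$ satisfying \eqref{period} with
$I+\tau\subset[\log X-L-1,\log X]$. So the set of $x\le X$ with $\bE(x)\in V$
has measure at least $\frac12\eta e^{-L-1}X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that a random race, chosen in either of the ways allowed
in Theorem \ref{poisson}, has the required property with probability $1-o(1)$.
Fix $\eps>0$. Let $B$ be an open ball such that the concentric ball of twice
the radius lies in $U$. Let $\kappa>0$ be the standard Gaussian measure of
$B$, and choose $J$ with $(1-\kappa)^J<\eps$.

Let $M>1$, put $t_j=M^j$, and consider the random vectors
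\[
\mathbf G_j=\biggl(\frac{N_i(t_j)-t_j}{\sqrt{t_j}}\biggr)_{1\le i\le r}
\qquad(1\le j\le J).
\]
The contribution to $\mathbf G_j$ of the time interval $[0,t_j/M]$ has mean
square $r/M$, and the contributions of the intervals $(t_j/M,t_j]$ are
independent. By the central limit theorem, $\mathbf G_1,\dots,\mathbf G_J$
converge jointly, as $M\to\infty$, to independent standard Gaussian vectors.
We may therefore fix $M$ so that, with probability greater than $1-\eps$, at
least one $\mathbf G_j$ lies in $B$.

Now let $Q\to\infty$, and write $x_j=t_j\sigma_q^2$. Given $q$, each $a_i$ is
uniformly distributed over the reduced classes. There are $o(\varphi(q))$
primes up to $q$, and $O(\sqrt{x_J})=o(\varphi(q))$ proper prime powers up to
$x_J$. With probability $1-o(1)$, none of these numbers lies in any of the
classes $a_i$. In that case
\[
\psi(x_j;q,a_i)=(1+o(1))\,\pi(x_j;q,a_i)\log q,
\]
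because $\log x_J\sim\log q$. By Theorem \ref{poisson}, the vectors
\[
\mathbf Z_j=\biggl(\frac{\psi(x_j;q,a_i)/\log q-t_j}{\sqrt{t_j}}
\biggr)_{1\le i\le r}
\]
converge jointly in distribution to the $\mathbf G_j$. Since $B$ is open, the
probability that some $\mathbf Z_j$ lies in $B$ is at least $1-\eps-o(1)$.

By \eqref{Fdef}, the $i$-th entry of
$\sigma_q^{-1}(\bF(\log x_j)-\bc)-\mathbf Z_j$ equals
\[
-\frac{R(x_j;q,a_i)}{\sqrt{t_j}\,\sigma_q^2}-\frac{c(q,a_i)}{\sigma_q}.
\]
By Lemma \ref{Rsmall} and \eqref{cbound}, outside an event of probability
$o(1)$ this is $o(1)$ for all $i$ and $j$. Hence, with probability at least
$1-\eps-o(1)$, there is a $j$ for which
\[
\bF(\log x_j)-\bc\in\sigma_qU.
\]
For every such race, Lemma \ref{recur} applies with $V=\sigma_qU$. As $\eps$
was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{every}]
Let $x=\delta\sigma_q^2$, where $\delta>0$ is a small absolute constant, and
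let $q$ be large. Then $\log x\sim\log q$. So each of the intervals
$(x/8,x/4]$ and $(x/2,x]$ contains at least $\delta\varphi(q)/9$ primes not
dividing $q$.

Uniformly for $h\ge1$, the number of primes $p\le x$ with $p+h$ prime is
$\ll\frac{h}{\varphi(h)}\,x/\log^2x$ (\cite{MV}, Corollary 3.14). Thus the
number of pairs of primes $p<p'\le x$ with $p\equiv p'\pmod q$ is
\[
\ll\frac{x}{\log^2x}\,\frac{q}{\varphi(q)}\sum_{n\le x/q}\frac{n}{\varphi(n)}
\ll\frac{x^2}{\varphi(q)\log^2x}\ll\delta^2\varphi(q).
\]
Discard the primes belonging to such pairs. The remaining primes lie in
distinct classes. Next discard those whose class $a$ contains a proper prime
power up to $x$, or satisfies $|R(y;q,a)|>q^{2/3}$ for $y=x/4$ or $y=x$. By
Lemma \ref{Rsmall}, this removes $o(\varphi(q))$ further primes. If $\delta$ is
small enough, at least $\delta\varphi(q)/10$ primes survive in each interval.

Let $p\in(x/8,x/4]$ and $p'\in(x/2,x]$ be surviving primes, and let $a$ and
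$b$ be their classes. Then
\begin{align*}
\psi(x/4;q,a)-\psi(x/4;q,b)&=\log p\ge\log2,\\
\psi(x;q,b)-\psi(x;q,a)&=\log(p'/p)\ge\log2.
\end{align*}
For large $q$ we have $(\varphi(q)\log2-2q^{2/3})/\sqrt x>q^{1/3}$. By
\eqref{Fdef}, the difference $F(u;q,a)-F(u;q,b)$ exceeds $q^{1/3}$ at
$u=\log(x/4)$, and is less than $-q^{1/3}$ at $u=\log x$. By \eqref{cbound},
Lemma \ref{recur} applies to both half-planes $\{z_1>z_2\}$ and
$\{z_1<z_2\}$. This proves the theorem with $c=\delta^2/100$.
\end{proof}

\section{Proof of Theorem \ref{poisson}}

We use the asymptotic formula of Green, Tao and Ziegler \cite{GT1,GT2,GTZ} for
prime values of linear forms. The coefficients of our forms are as large as a
multiple of $\log Q$, so we need the extension due to Bienvenu. The following
is a special case of the main theorem of \cite{Bi}.

\begin{lem}\label{linear}
Fix positive integers $d,k$ and positive numbers $A,\kappa$. Let
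$L_1,\dots,L_k$ be affine-linear forms in $d$ variables, whose coefficients
and constant terms are integers of absolute value at most $(\log N)^A$.
Suppose that their linear parts are nonzero and pairwise linearly independent,
and that
\[
\beta_p=\Bigl(\frac{p}{p-1}\Bigr)^k\,
\frac{\#\{\by\in(\Z/p\Z)^d:\ p\nmid L_1(\by)\cdots L_k(\by)\}}{p^d}
\]
is nonzero for every prime $p$. Let $\mathcal K\subset[-N,N]^d$ be a convex
body of volume at least $\kappa N^d$ on which all the forms are positive.
Then, as $N\to\infty$,
\[
\sum_{\by\in\mathcal K\cap\Z^d}\ \prod_{l=1}^k\Lambda(L_l(\by))
=(1+o(1))\vol(\mathcal K)\prod_p\beta_p,
\]
uniformly in the forms and in $\mathcal K$.
\end{lem}

We first treat unrestricted moduli. Implied constants may depend on $r$, on
the $t_j$, and on the order $k$ of the moment considered below. Dependence on
the parameter $w$ is indicated by a subscript.

Fix a large number $w$, and let $W=\prod_{p\le w}p$. Let $\Omega_w$ be the set
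of integer points $(q,a_1,\dots,a_r)$ in the convex region
\begin{equation}\label{region}
Q<q\le2Q,\qquad 0<a_i\le q\quad(1\le i\le r)
\end{equation}
such that no prime $p\le w$ divides both $q$ and one of the $a_i$. For a point
of $\Omega_w$, put
\[
\vartheta=\prod_{p\le w,\ p\mid q}\Bigl(1-\frac1p\Bigr),\qquad
H=\vartheta\log Q,
\]
and
\[
Y_i(t)=\#\{1\le n\le tH:\ a_i+nq\text{ is prime}\}.
\]
Set $t_0=0$ and $X_{ij}=Y_i(t_j)-Y_i(t_{j-1})$, and write
$(X)_m=X(X-1)\cdots(X-m+1)$. We claim that, if the $k_{ij}$ are fixed
nonnegative integers with sum $k\ge1$ and $w>k+1$, then
\begin{equation}\label{moments}
\EE\prod_{i,j}(X_{ij})_{k_{ij}}
=\Bigl(1+O\Bigl(\frac1w\Bigr)+o_w(1)\Bigr)
\prod_{i,j}(t_j-t_{j-1})^{k_{ij}}
\end{equation}
as $Q\to\infty$, where $\EE$ denotes the mean over $\Omega_w$.

The set $\Omega_w$ is cut out of \eqref{region} by congruences modulo $W$. So
it is enough to prove \eqref{moments} for the mean over one of the permitted
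classes, say
\[
q=q_0+Wy_0,\qquad a_i=b_i+Wy_i,\qquad 0\le q_0,b_i<W.
\]
On this class $\vartheta$ and $H$ are constant. The point
$\by=(y_0,\dots,y_r)$ runs over the integer points of a convex set
$\mathcal K\subset[-2Q,2Q]^{r+1}$ of volume $\gg_wQ^{r+1}$, and there are
$(1+o_w(1))\vol(\mathcal K)$ such points.

List the pairs $(i,j)$, each repeated $k_{ij}$ times, as
$(i_1,j_1),\dots,(i_k,j_k)$. Let $\mathcal N$ be the set of $\bn\in\Z^k$ such
that
\[
t_{j_l-1}H<n_l\le t_{j_l}H\qquad(1\le l\le k)
\]
and the pairs $(i_l,n_l)$ are distinct. Then $\prod(X_{ij})_{k_{ij}}$ is the
number of $\bn\in\mathcal N$ for which all of
\[
L_l(\by)=a_{i_l}+n_lq=b_{i_l}+n_lq_0+W(y_{i_l}+n_ly_0)\qquad(1\le l\le k)
\]
are prime. These forms have coefficients $O_w(\log Q)$ and pairwise
independent linear parts. On $\mathcal K$ they satisfy $Q<L_l\ll Q\log Q$.

Let $\beta_p(\bn)$ be their local factors, and write
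\[
\fS_0(\bn)=\prod_{p\le w}\beta_p(\bn),\qquad
\fS_1(\bn)=\prod_{p>w}\beta_p(\bn).
\]
For $p>w$, each form is divisible by $p$ with probability exactly $1/p$. As
$p>k$, this gives $\beta_p>0$. If $\beta_p=0$ for some $p\le w$, then the forms
are never all prime on $\mathcal K$. Otherwise Lemma \ref{linear} applies. The
points at which some $L_l$ is a proper prime power, and the points on the
boundary of $\mathcal K$, number $O_w(Q^{r+1/2}\log Q)$. In all cases, then,
the proportion of $\by$ for which all the forms are prime is
\begin{equation}\label{prob}
(1+o_w(1))\frac{\fS_0(\bn)\fS_1(\bn)}{(\log Q)^k}+O_w(Q^{-1/3}),
\end{equation}
uniformly for $\bn\in\mathcal N$.

We now sum over $\bn$. For $p\le w$ we have
\[
\beta_p(\bn)=\prod_{l=1}^k\frac{p}{p-1}\,1_{p\,\nmid\,b_{i_l}+n_lq_0}.
\]
If $p\nmid q_0$, the mean of this over $\bn$ modulo $p$ is $1$. If $p\mid q_0$,
then $p$ divides no $b_i$, and $\beta_p(\bn)=(p/(p-1))^k$. Hence $\fS_0$ is a
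nonnegative function of $\bn$ modulo $W$, with mean $\vartheta^{-k}$. Also,
each class modulo $W$ contains
\begin{equation}\label{count}
\bigl(1+O_w(1/\log Q)\bigr)\Bigl(\frac HW\Bigr)^k
\prod_{i,j}(t_j-t_{j-1})^{k_{ij}}
\end{equation}
elements of $\mathcal N$. By \eqref{prob} and \eqref{count}, the claim
\eqref{moments} will follow once we show that $|\fS_1(\bn)-1|$ has mean
$O(1/w)+o_w(1)$ over the elements of $\mathcal N$ in any one class modulo $W$.

Let $\mathcal P$ be the set of pairs $l<l'$ with $i_l=i_{l'}$, and let
$m=\#\mathcal P$. For every $p>w$ we have $\beta_p=1+O(1/p)$. Suppose that
$p>w$ divides none of the differences $n_l-n_{l'}$ with
$(l,l')\in\mathcal P$. Then the linear parts are pairwise independent modulo
$p$, so any two of the forms are both divisible by $p$ with probability
$p^{-2}$. By inclusion-exclusion,
\[
\beta_p=\Bigl(\frac p{p-1}\Bigr)^k\Bigl(1-\frac kp+O(p^{-2})\Bigr)
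=1+O(p^{-2}).
\]
Consequently there is a constant $C$, depending only on $k$, such that
\begin{equation}\label{S1}
|\fS_1(\bn)-1|\le e^{C/w}\prod_{(l,l')\in\mathcal P}g(n_l-n_{l'})-1,
\qquad
g(h)=\prod_{\substack{p\mid h\\ p>w}}\Bigl(1+\frac Cp\Bigr).
\end{equation}
If $m=0$, this is the required bound. If $m\ge1$, the product over
$\mathcal P$ is at most the average of the $m$ numbers $g(n_l-n_{l'})^m$.
Moreover, for some $C_1$ depending only on $k$,
\[
g(h)^m\le\sum_{\substack{d\mid h\\ (d,W)=1}}\frac{\mu^2(d)C_1^{\omega(d)}}{d}.
\]
Let $(d,W)=1$. Among the $\bn\in\mathcal N$ in a given class modulo $W$, the
proportion with $d\mid n_l-n_{l'}$ is at most $1/d+O_w(1/\log Q)$. It is zero
if $d>t_J\log Q$, because $n_l\ne n_{l'}$. So the mean of $g(n_l-n_{l'})^m$ is
at most
\[
\prod_{p>w}\Bigl(1+\frac{C_1}{p^2}\Bigr)
+O_w\Bigl(\frac{(\log\log Q)^{C_1}}{\log Q}\Bigr)
=1+O\Bigl(\frac1w\Bigr)+o_w(1).
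\]
Inserting this in \eqref{S1} gives the required bound, and \eqref{moments} is
proved.

There are only countably many arrays $(k_{ij})$. We may therefore let
$w=w(Q)$ tend to infinity so slowly that every factorial moment in
\eqref{moments} converges to $\prod(t_j-t_{j-1})^{k_{ij}}$. These are the
factorial moments of independent Poisson variables, whose joint law is
determined by its moments. Thus, for a uniformly chosen point of $\Omega_w$,
\begin{equation}\label{Yconv}
(Y_i(t_j))_{i,j}\longrightarrow(N_i(t_j))_{i,j}\qquad\text{in distribution.}
\end{equation}

It remains to pass from $\Omega_w$ to races, and from $Y_i$ to $\pi$. The
races with $Q<q\le2Q$ form a subset of $\Omega_w$ of size $\gg Q^{r+1}$. At
any other point of $\Omega_w$, either two of the $a_i$ coincide, or some prime
$p>w$ divides both $q$ and some $a_i$. The number of such points is
\[
\ll Q^r+\sum_{p>w}\frac{Q^{r+1}}{p^2}=o(Q^{r+1}).
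\]
So \eqref{Yconv} also holds for a random race. Next,
\[
1\ge\frac{\varphi(q)}{\vartheta q}\ge1-\sum_{p\mid q,\ p>w}\frac1p,
\]
and the last sum has mean $O(1/w)$. Hence $\sigma_q^2/(qH)\to1$ in
probability. Also, the probability that some $a_i$ is itself prime is $o(1)$.
It follows that, for any fixed small $\eps>0$, with probability $1-o(1)$ we
have
\begin{equation}\label{sandwich}
Y_i(t_j-\eps)\le\pi(t_j\sigma_q^2;q,a_i)\le Y_i(t_j+\eps)
\qquad\text{for all }i,j.
\end{equation}
Apply \eqref{Yconv} to the $2J$ times $t_j\pm\eps$, choosing $w(Q)$
accordingly. The outer terms in \eqref{sandwich} then agree for all $i,j$ with
probability at least $1-2rJ\eps-o(1)$. The middle term depends on neither $w$
nor $\eps$. Letting $\eps\to0$, we obtain the theorem for unrestricted moduli.

For prime moduli, restrict $\Omega_w$ to points with $q$ prime. Only classes
with $(q_0,W)=1$ occur, and $\vartheta=1$. Adjoin the form
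$L_0(\by)=q_0+Wy_0$ to $L_1,\dots,L_k$. Its linear part is independent of each
of the others modulo every prime $p>w$. So the estimates for $\beta_p$ with
$p>w$, and hence for $\fS_1$, remain valid for the enlarged system. The product
of the local factors at $p\le w$ is multiplied by $W/\varphi(W)$. By the prime
number theorem for progressions, the number of integer points of $\mathcal K$
with $L_0$ prime is
\[
(1+o_w(1))\frac{W}{\varphi(W)}\,\frac{\vol(\mathcal K)}{\log Q}.
\]
Dividing by this number, we recover \eqref{prob}, and with it \eqref{moments}
and \eqref{Yconv}. All but a proportion $O(1/Q)$ of the points are now races,
and $\varphi(q)/q\to1$. Thus \eqref{sandwich} holds as before, and the proof is
complete.

\begin{thebibliography}{99}

\bibitem{BHU} A. Bailleul, M. Hayani and T. Untrau, {\it A Wasserstein metric
approach to generalized Skewes' numbers. I. Prime number races},
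arXiv:2603.20093.

\bibitem{Ba} W. D. Banks, {\it The Alp\"oge--Claude proof of the Riemann
hypothesis}, arXiv:2612.09198.

\bibitem{Bi} P.-Y. Bienvenu, {\it A higher-dimensional Siegel--Walfisz
theorem}, Acta Arith. {\bf 179} (2017), 79--100.

\bibitem{D} L. Devin, {\it Limiting properties of the distribution of primes
in an arbitrarily large number of residue classes}, Canad. Math. Bull.
{\bf 63} (2020), 837--849.

\bibitem{FK1} K. Ford and S. Konyagin, {\it The prime number race and zeros of
$L$-functions off the critical line}, Duke Math. J. {\bf 113} (2002),
313--330.

\bibitem{FK2} K. Ford and S. Konyagin, {\it Chebyshev's conjecture and the
prime number race}, IV International Conference ``Modern Problems of Number
Theory and its Applications'' (Tula, 2001), Part II, Moscow, 2002, 67--91.

\bibitem{G} P. X. Gallagher, {\it On the distribution of primes in short
intervals}, Mathematika {\bf 23} (1976), 4--9.

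\bibitem{GT1} B. Green and T. Tao, {\it Linear equations in primes}, Ann. of
Math. (2) {\bf 171} (2010), 1753--1850.

\bibitem{GT2} B. Green and T. Tao, {\it The M\"obius function is strongly
orthogonal to nilsequences}, Ann. of Math. (2) {\bf 175} (2012), 541--566.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, {\it An inverse theorem for the
Gowers $U^{s+1}[N]$-norm}, Ann. of Math. (2) {\bf 176} (2012), 1231--1372.

\bibitem{K1} J. Kaczorowski, {\it A contribution to the Shanks--R\'enyi race
problem}, Quart. J. Math. Oxford (2) {\bf 44} (1993), 451--458.

\bibitem{K2} J. Kaczorowski, {\it On the Shanks--R\'enyi race problem mod 5},
J. Number Theory {\bf 50} (1995), 106--118.

\bibitem{K3} J. Kaczorowski, {\it On the Shanks--R\'enyi race problem}, Acta
Arith. {\bf 74} (1996), 31--46.

\bibitem{KT} S. Knapowski and P. Tur\'an, {\it Comparative prime-number theory
I--III}, Acta Math. Acad. Sci. Hungar. {\bf 13} (1962), 299--364.

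\bibitem{KWX} N. Kravitz, K. Woo and M. W. Xu, {\it The distribution of prime
values of random polynomials}, preprint, 2025.

\bibitem{Le} S.-K. Leung, {\it Moments of primes in progressions to a large
modulus}, preprint, 2024.

\bibitem{Li} J. E. Littlewood, {\it Sur la distribution des nombres premiers},
C. R. Acad. Sci. Paris {\bf 158} (1914), 1869--1872.

\bibitem{MN} G. Martin and N. Ng, {\it Inclusive prime number races}, Trans.
Amer. Math. Soc. {\bf 373} (2020), 3561--3607.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, {\it Multiplicative Number
Theory I. Classical Theory}, Cambridge University Press, Cambridge, 2007.

\bibitem{RS} M. Rubinstein and P. Sarnak, {\it Chebyshev's bias}, Experiment.
Math. {\bf 3} (1994), 173--197.

\bibitem{Sn} J. Sneed, {\it Prime and quasi-prime number races}, Ph.D. thesis,
University of Illinois at Urbana-Champaign, 2009.

\bibitem{St} H. M. Stark, {\it A problem in comparative prime number theory},
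Acta Arith. {\bf 18} (1971), 311--320.

\end{thebibliography}

\end{document}
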